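\documentclass[twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\title[A Finiteness Theorem under Bounded Ricci Curvature]{A Finiteness Theorem for Noncollapsed Manifolds with Bounded Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}
Let $\mathcal M(n,v,D)$ be the class of closed connected Riemannian $n$-manifolds with
\[ |\Ric|\le n-1,\qquad \Vol\ge v,\qquad \diam\le D. \]
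Cheeger and Naber~\cite{CN} prove that it contains finitely many diffeomorphism types if $n=4$. In any dimension, Anderson and Cheeger~\cite{AC} obtain finiteness from a bound on $\int|\Rm|^{n/2}$. That bound forces all tangent cones of all limit spaces to be flat. For $n\ge5$ it fails along such basic sequences as B\"ohm's Einstein metrics on spheres~\cite{Bohm}. This raises the problem of finding a curvature condition which allows non-flat cones and still gives finiteness, and of deciding how weak it can be.

We treat the problem for the scale-invariant conditions
\begin{equation}\label{morrey}
r^{2p-n}\int_{B(x,r)}|\Rm|^p\le K\quad\text{for all }x\text{ and all }r\le1 .
\end{equation}
Our main result, Theorem~\ref{main}, says that finiteness holds for every $p>(n-1)/2$, and that it fails for every $p<(n-1)/2$ when $n=7,11,15,\dots$. In particular, the $L^{n/2}$ norm of Anderson and Cheeger may be replaced by the weak $L^{n/2}$ norm. For $n=5$ any $p>2$ suffices, while \eqref{morrey} with $p=2$ always holds by Jiang and Naber~\cite{JN}. We also obtain two results with no hypothesis on the full curvature tensor, one for Einstein $5$-manifolds and one for nearly K\"ahler $6$-manifolds; see Corollary~\ref{einstein}. We do not decide the endpoint $p=(n-1)/2$, nor whether all Einstein members of $\mathcal M(n,v,D)$ fall into finitely many diffeomorphism types.

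The central estimate is Theorem~\ref{neck}, stated in Section~\ref{statement}. It compares an almost conical annulus with a single cone, with constants independent of the ratio of the radii. Sections~\ref{first} and~\ref{second} contain two lemmas, from which Theorem~\ref{neck} is deduced in Section~\ref{proof}. Section~\ref{result} contains the main result and its proof.

For minimal submanifolds, estimates of this kind rest on Simon's \L ojasiewicz inequality~\cite{Simon}. Versions on annuli of arbitrary length are due to Imagi~\cite{Imagi} for calibrated submanifolds and to Edelen~\cite{Edelen} for hypersurfaces. Edelen derives a finiteness theorem by an induction on densities, which we follow in Proposition~\ref{decomposition}. The result closest to Theorem~\ref{neck} is the uniqueness theorem of Colding and Minicozzi~\cite{CM} for tangent cones of Einstein manifolds, with its effective form. They apply a \L ojasiewicz inequality to the level sets of a Green function. Here no Einstein equation is assumed, so the metric must first be smoothed. We then use hypersurfaces of constant mean curvature, as Ozuch~\cite{Ozuch} does on necks modelled on flat cones, and a monotonicity of their area which appears in Bray's work~\cite{Bray}.

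\section{Statement of Theorem~\ref{neck}}\label{statement}
Let $n\ge4$, $m=n-1$, and $\mathcal C\subset\mathcal M(n,v,D)$. For $(M,g)\in\mathcal C$ let $V(x,r)$ be the volume of $B(x,r)$ divided by that of an $r$-ball in hyperbolic $n$-space. By the Bishop--Gromov inequality $V$ is non-increasing in $r$, and it is uniformly positive for $r\le1$. Let $r_h(x)\in(0,1]$ be the $C^{1,1/2}$ harmonic radius at $x$, and set
\[ \rho(x)=\inf_{y\in M}\bigl(r_h(y)+d(x,y)\bigr). \]
The function $\rho$ is positive and $1$-Lipschitz, and $V(x,r)\to1$ uniformly as $r/\rho(x)\to0$.

A \emph{limit} of $\mathcal C$ is a pointed Gromov--Hausdorff limit $(X,x)$ of a sequence $(M_i,r_i^{-2}g_i,x_i)$ with $(M_i,g_i)\in\mathcal C$ and $0<r_i\le1$. It is a \emph{limit cone} if $r_i\to0$ and $X$ is a metric cone with vertex $x$. The \emph{density} of $X$ at $z$ is the limit, as $r\to0$, of the volume of $B(z,r)$ divided by that of a Euclidean $r$-ball. Points of density $1$ are \emph{regular}, and the others are \emph{singular}. The density of a cone means its density at the vertex.

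We use the following results of Anderson~\cite{Anderson}, Colding~\cite{Colding}, and Cheeger and Colding~\cite{CC1,CC2}.
\begin{itemize}
\item[(F1)] Every sequence as above has a convergent subsequence, and volumes of balls converge.
\item[(F2)] Tangent cones of $X$ are limit cones. If $r_i\to0$, so are its tangent cones at infinity, and $X$ itself is a limit cone if $r^{-n}\Vol B(x,r)$ is constant. Limit cones have connected cross-sections, and the only one of density $1$ is $\mathbb R^n$.
\item[(F3)] There is $c(n)>0$ such that $V(x,r)\ge1-c$ and $r\le c$ imply $\rho(x)\ge cr$. The regular set of $X$ is open. Near each compact subset of it, $\rho/r_i$ is bounded below and the convergence is in $C^{1,\alpha}$ for all $\alpha<1$. If $r_i\to0$, the regular set is smooth and Ricci-flat.
\end{itemize}
By a diagonal argument, the set of limit cones is compact.

We say that $\mathcal C$ has \emph{isolated singularities} if no limit cone other than $\mathbb R^n$ splits off a line. Let $\mathcal Y$ be the set of cross-sections of limit cones, and $\mathcal Y_\theta$ the set of those whose cone has density $\theta$.

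\begin{proposition}\label{links}
Suppose $\mathcal C$ has isolated singularities. Then each $(Y,h)\in\mathcal Y$ is a smooth closed $m$-manifold with $\Ric_h=(m-1)h$, and $\mathcal Y$ is compact under smooth convergence up to diffeomorphism. If $\theta<1$, the operator $\Delta_h+m$ on functions is invertible for every $(Y,h)\in\mathcal Y_\theta$.
\end{proposition}
\begin{proof}
A tangent cone of a limit cone at a point other than the vertex splits off a line, and so is $\mathbb R^n$. By (F3), limit cones are smooth and Ricci-flat away from the vertex. The squared radius has Laplacian $2n$ and is thus smooth there. If a sequence of limit cones converges, then (F1), (F3) and elliptic regularity make the convergence smooth away from the vertex. This gives compactness. Finally, if $Y$ is not the unit sphere, the first positive eigenvalue of $-\Delta_h$ exceeds $m$ by the theorem of Lichnerowicz and Obata~\cite{Obata}.
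\end{proof}

For $x\in M$ set
\[ A_x(a,b)=\{y\in M: e^a\le d(x,y)\le e^b\}. \]
An \emph{$\eta$-neck of density $\theta$} is a triple $(x,a,b)$, where $a$, $b$ are integers, such that $b-a\ge10$, $e^b\le\eta$, and
\[ |V(x,r)-\theta|\le\eta\quad\text{for all }r\in[\eta e^a,\eta^{-1}e^b]. \]
A metric $g'$ is \emph{$C$-comparable} to a metric $g''$ if $C^{-1}g''\le g'\le Cg''$ and $|\nabla^{g''}g'|_{g''}\le C$.

\begin{theorem}\label{neck}
Suppose $\mathcal C$ has isolated singularities, and let $\theta<1$ be the density of a limit cone. There are $\eta,C>0$ with the following property.

Let $(x,a,b)$ be an $\eta$-neck of density $\theta$ in $(M,g)\in\mathcal C$. Then
\begin{equation}\label{rho}
C^{-1}d(x,\cdot)\le\rho\le C\,d(x,\cdot)\quad\text{on }A_x(a-8,b+8).
\end{equation}
Moreover, there are $(Y,h)\in\mathcal Y_\theta$ and an embedding $F:[a,b]\times Y\to M$ such that:
\begin{itemize}
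\item[(i)] $|\log d(x,F(t,y))-t|\le1$, and the image of $F$ contains $A_x(a+1,b-1)$;
\item[(ii)] $e^{-2t}F^*g$ is $C$-comparable to $dt^2+h$.
\end{itemize}
\end{theorem}

The point is that $C$ does not depend on $b-a$. Until the end of Section~\ref{proof} we assume that $\mathcal C$ has isolated singularities. Constants may depend on $\mathcal C$ and $\theta$, but never on the neck.

\section{First Lemma for Theorem~\ref{neck}: Lemma~\ref{smoothing}}\label{first}
At scale $r$ the Ricci curvature has size $r^2$, but we have no bounds on its derivatives. In this section we smooth the metric on a neck while keeping the rescaled Ricci curvature of size $O(r)$.

\begin{proposition}\label{approx}
Let $Pw=a^{kl}(y,w)\partial_k\partial_lw+Q(y,w,\partial w)$ act on vector-valued functions on the unit ball $B_1\subset\mathbb R^n$. Let $w$ be smooth with $\|w\|_{C^{1,1/2}}\le\Lambda$. Suppose that, on a neighbourhood of fixed size of the $1$-jet of $w$, the matrix $a^{kl}$ is uniformly positive and $a^{kl}$, $Q$ have given bounds on all derivatives. If $|Pw|\le\delta$ and $\delta$ is small enough, there is $\tilde w$ on $B_{1/2}$ with
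\[ \|\tilde w-w\|_{W^{2,2n}}\le C\delta,\qquad \|\tilde w\|_{C^\ell}\le C_\ell\quad\text{for all }\ell. \]
\end{proposition}
\begin{proof}
The interior $L^{2n}$ estimate bounds $w$ in $W^{2,2n}(B_{3/4})$. The linearization of $P$ at $w$ thus has Lipschitz leading coefficients, bounded first order coefficients, and zeroth order coefficients bounded in $L^{2n}$. On a ball $B'$ of small fixed radius it is, after scaling, a small perturbation of a scalar operator with constant coefficients. Hence it is an isomorphism $W^{2,2n}\cap W_0^{1,2n}(B')\to L^{2n}(B')$ with uniformly bounded inverse.

Since $W^{2,2n}\subset C^{1,1/2}$, the map $P:W^{2,2n}\to L^{2n}$ has bounded second derivative near $w$. The inverse function theorem gives an exact solution on $B'$ within $C\delta$ of $w$ in $W^{2,2n}$. By Schauder theory this solution has interior bounds of all orders. Cover $B_{1/2}$ by a bounded number of the concentric half-size balls, and combine the solutions by a partition of unity.
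\end{proof}

Proposition~\ref{approx} applies chart by chart to tensor fields. It also applies to maps between manifolds, if we form the last sum in a Euclidean space containing the target and then project back to the target.

We write the cone metric over $(Y,h)$ as $g_Y=e^{2\tau}(d\tau^2+h)$ on $\mathbb R\times Y$.

\begin{lemma}\label{smoothing}
There are constants $C_\ell$ such that, given $\epsilon>0$ and an integer $k$, the following holds for all small $\eta$. Let $(x,a,b)$ be an $\eta$-neck of density $\theta$. Then \eqref{rho} holds. For the integers $j\in[a,b]$ there are $Y_j\in\mathcal Y_\theta$ and embeddings $\Phi_j:(-0.8,0.8)\times Y_j\to M$, and there is a metric $\tilde g$ on the union of their images, such that:
\begin{itemize}
\item[(a)] $|\log d(x,\Phi_j)-j-\tau|\le\epsilon$, and the image of $\Phi_j$ contains $A_x(j-0.7,j+0.7)$;
\item[(b)] $\|e^{-2j}\Phi_j^*g-g_{Y_j}\|_{C^1}\le\epsilon$ and $\|e^{-2j}\Phi_j^*\tilde g-g_{Y_j}\|_{C^k}\le\epsilon$;
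\item[(c)] $e^{-2j}\Phi_j^*\tilde g$ and $\Phi_{j\pm1}^{-1}\circ\Phi_j$ have $C^\ell$ norm at most $C_\ell$ for every $\ell$;
\item[(d)] $\|\Ric(e^{-2j}\Phi_j^*\tilde g)\|_{C^\ell}\le C_\ell e^j$ for every $\ell$.
\end{itemize}
\end{lemma}
\begin{proof}
Here $o(1)$ denotes a quantity which tends to $0$ with $\eta$, uniformly in the neck and in $j$.

Take any sequence of necks with $\eta\to0$, and rescale each by $e^{-j}$ for some $j\in[a,b]$. By (F1) and (F2) a subsequence converges to a limit cone of density $\theta$. By (F3) and Proposition~\ref{links}, for small $\eta$ there are therefore embeddings $\Phi_j:[-10,10]\times Y_j\to M$, whose images contain $A_x(j-9,j+9)$, with
\begin{equation}\label{charts}
\|e^{-2j}\Phi_j^*g-g_{Y_j}\|_{C^{1,1/2}}+\sup|\log d(x,\Phi_j)-j-\tau|=o(1).
\end{equation}
The same argument gives the lower bound in \eqref{rho}. Since $V(x,e^a)\le(1+\theta)/2$, we have $\rho(x)\le Ce^a$, which gives the upper bound.

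Set $G_j=e^{-2j}\Phi_j^*g$. Consider harmonic maps from $([-10,10]\times Y_j,G_j)$ to the cone which are the identity on the boundary. At $G_j=g_{Y_j}$ and the identity map, the linearized operator is the rough Laplacian on vector fields with Dirichlet conditions, because the cone is Ricci-flat. It is invertible. The implicit function theorem thus gives a harmonic diffeomorphism which is $o(1)$-close to the identity in $C^{2,1/2}$. We compose $\Phi_j$ with its inverse, which preserves \eqref{charts}. The DeTurck vector field of $G_j$ relative to $g_{Y_j}$ now vanishes, so that
\[ -\tfrac12G_j^{kl}\nabla_k\nabla_lG_j+Q(G_j,\nabla G_j)=\Ric(G_j)=O(e^{2j}). \]
Here $\nabla$ and $Q$ are determined by $g_{Y_j}$. Proposition~\ref{approx} gives metrics $\tilde G_j$ on $\{|\tau|\le5\}$, bounded in every $C^\ell$, with
\begin{equation}\label{Gj}
\|\tilde G_j-G_j\|_{W^{2,2n}}\le Ce^{2j},\qquad\|\Ric(\tilde G_j)\|_{L^{2n}}\le Ce^{2j}.
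\end{equation}

For $j<b$ consider $T_j=\Phi_{j+1}^{-1}\circ\Phi_j$ on $\{|\tau|\le3\}$. It changes $\tau$ by $-1+o(1)$. It is an isometry from $G_j$ to $e^2G_{j+1}$, so it is bounded in $C^{2,1/2}$. By \eqref{Gj} its tension field with respect to $\tilde G_j$ and $e^2\tilde G_{j+1}$ is $O(e^{2j})$. Proposition~\ref{approx} gives a map $\tilde T_j$ on $\{|\tau|\le2\}$, bounded in every $C^\ell$, which is within $Ce^{2j}$ of $T_j$ in $C^1$. By interpolation it is $o(1)$-close to $T_j$ in $C^2$. Moreover,
\begin{equation}\label{overlap}
|e^2\tilde T_j^*\tilde G_{j+1}-\tilde G_j|\le Ce^{2j}.
\end{equation}

Using a cut-off function and the exponential map, choose a diffeomorphism $\sigma_j$ which is $o(1)$-close to the identity in $C^2$, equals $T_j^{-1}\circ\tilde T_j$ for $\tau\in[0.15,0.85]$, and equals the identity for $\tau\notin[0.1,0.9]$. Replace $\Phi_j$ by $\Phi_j\circ\sigma_j$, and restrict all the $\Phi_j$ to $\{|\tau|<0.8\}$. No $\Phi_j$ has been changed where $\tau<0$. Hence the new transition maps are restrictions of the $\tilde T_j$. Only consecutive images meet.

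Define $\tilde g=e^{2j}\Phi_{j*}\tilde G_j$, passing from the $j$th expression to the next by a fixed cut-off function of $\tau\in[0.4,0.6]$. Then (a), (c) and the first part of (b) hold. By \eqref{overlap}, $e^{-2j}\Phi_j^*\tilde g-\tilde G_j$ is $O(e^{2j})$ in $C^0$. Interpolating this estimate, \eqref{charts} and \eqref{Gj} against the bounds on all higher derivatives gives (d) and the second part of (b).
\end{proof}

\section{Second Lemma for Theorem~\ref{neck}: Lemma~\ref{loj}}\label{second}
For a metric $h$ on a closed $m$-manifold $Y$, with scalar curvature $R_h$, set
\[ S(h)=\int_Y\bigl(R_h-(m-1)(m-2)\bigr)\,dv_h,\qquad E(h)=\Ric_h-(m-1)h. \]
The gradient of $S$ is $-E+\frac12(\tr E)h$. If $E(h)=0$, then $S(h)=2(m-1)\Vol(h)$.

The next lemma is a \L ojasiewicz--Simon inequality. We give the proof, which follows Simon's reduction~\cite{Simon}; compare~\cite{CM}.

\begin{lemma}\label{loj}
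The densities of limit cones form a finite set. There are $k$, $\epsilon>0$, $C$ and $\sigma\in(0,1]$ such that, if $(Y,h_0)\in\mathcal Y$ and $h$ is a smooth metric with $\|h-h_0\|_{C^k}\le\epsilon$, then
\begin{equation}\label{lojineq}
|S(h)-2(m-1)\Vol(h_0)|\le C\|E(h)\|_{C^1(h)}^{1+\sigma}.
\end{equation}
\end{lemma}
\begin{proof}
Fix $(Y,h_0)$. For small symmetric $2$-tensors $\kappa$ of class $C^{2,1/2}$ set
\[ \tilde S(\kappa)=S(h_0+\kappa)-\tfrac12\int|\dv_{h_0}\kappa|^2\,dv_{h_0}. \]
Its $L^2(h_0)$-gradient $\mathcal G:C^{2,1/2}\to C^{0,1/2}$ is real-analytic, and $\mathcal G(0)=0$.

We check that the formally self-adjoint operator $D\mathcal G(0)$ is elliptic. Given a unit covector $\xi$, write $\kappa=\kappa'+\kappa''$, where $\kappa'(\xi,\cdot)=0$ and $\kappa''$ is a symmetric product of $\xi$ with a covector. The symbol coming from $S$ kills $\kappa''$, and sends $\kappa'$ to a non-zero constant times $\kappa'-(\tr\kappa')(h_0-\xi\otimes\xi)$. This is an automorphism of the space of tensors $\kappa'$ because $m\ne2$. The symbol coming from the divergence term kills $\kappa'$, and is an automorphism of the space of tensors $\kappa''$.

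Let $\Pi$ be the orthogonal projection onto the finite-dimensional kernel of $D\mathcal G(0)$. Then $\mathcal G+\Pi$ has a real-analytic local inverse $\Psi$. For small $\kappa$ put $z=\Pi\kappa$, and let $\delta=\|\mathcal G(\kappa)\|_{C^{0,1/2}}$. Since $\kappa=\Psi(z+\mathcal G(\kappa))$, we have $\|\kappa-\Psi(z)\|_{C^{2,1/2}}\le C\delta$. Thus $\mathcal G$ has norm at most $C\delta$ on the segment from $\kappa$ to $\Psi(z)$. For the analytic function $f=\tilde S\circ\Psi$ on the kernel, this gives
\[ |\tilde S(\kappa)-f(z)|\le C\delta^2,\qquad|\nabla f(z)|\le C\delta. \]
By \L ojasiewicz's inequality, $|f(z)-f(0)|\le C|\nabla f(z)|^{1+\sigma}$ for some $\sigma\in(0,1]$. Hence $|\tilde S(\kappa)-\tilde S(0)|\le C\delta^{1+\sigma}$.

By Ebin's slice theorem~\cite{Ebin}, every metric sufficiently $C^\infty$-close to $h_0$ is isometric to $h_0+\kappa$ with $\kappa$ small and $\dv_{h_0}\kappa=0$. For such $\kappa$ the divergence term and its gradient vanish. As \eqref{lojineq} is invariant under isometry, it holds on a $C^\infty$-neighbourhood of $h_0$.

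In particular, all solutions of $E(h)=0$ in this neighbourhood have the same volume. By Proposition~\ref{links}, finitely many such neighbourhoods cover, up to isometry, all metrics which are $\epsilon$-close in $C^k$ to a member of $\mathcal Y$, for suitable $k$ and $\epsilon$. Both assertions follow.
\end{proof}

We shall combine Lemma~\ref{loj} with the following elementary fact. No sign condition is imposed on $q$.

\begin{proposition}\label{sum}
Let $0<\gamma<1$, $\beta>1-\gamma$ and $\Lambda>0$. Let $q:[a,b]\to[-\Lambda,\Lambda]$ be non-increasing. For the integers $j\in[a+1,b-2]$ set $d_j=q(j-1)-q(j+2)$, and suppose $|q(j)|\le\Lambda d_j^\gamma$. Then $\sum_jd_j^\beta\le C(\beta,\gamma,\Lambda)$.
\end{proposition}
\begin{proof}
The interval $I_j=[q(j+2),q(j-1)]$ has length $d_j$ and contains $q(j)$. No point lies in the interior of more than three such intervals. If $\delta<d_j\le2\delta$, then $I_j\subset[-C\delta^\gamma,C\delta^\gamma]$. So there are at most $C\delta^{\gamma-1}$ such indices, and they contribute at most $C\delta^{\beta+\gamma-1}$. Now sum over $\delta=2^{-i}\Lambda$, $i\ge0$.
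\end{proof}

\section{Proof of Theorem~\ref{neck}}\label{proof}
Apply Lemma~\ref{smoothing} with $k$ large and $\epsilon$ small. This already gives \eqref{rho}. All geometric quantities in this section refer to $\tilde g$.

We first foliate the neck. In the cone over $(Y,h)\in\mathcal Y_\theta$ the hypersurface $\{\tau=s\}$ has mean curvature $me^{-s}$. The linearized mean curvature operator there is a constant multiple of $\Delta_h+m$. By Proposition~\ref{links} its inverse is bounded uniformly over $\mathcal Y_\theta$.

Let $|t-j|\le0.6$. By the implicit function theorem, in the chart $\Phi_j$ there is a unique $C^{2,1/2}$-small graph over $\{\tau=t-j\}$ whose image $\Sigma_t$ has mean curvature $me^{-t}$. The graph function depends smoothly on $t$. It tends to zero with $\epsilon$, together with any fixed number of derivatives in $t$ and $y$, and all its derivatives are uniformly bounded.

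By (a), (c) and interpolation, the transition maps change $\tau$ by $\mp1$ up to an error which is small in $C^3$. They therefore carry these graphs to small graphs. By uniqueness, $\Sigma_t$ does not depend on the choice of $j$. Thus the $\Sigma_t$, $t\in[a,b]$, foliate a region containing $A_x(a+1,b-1)$.

Let $(Y,h)=Y_b$, and parametrize $\Sigma_b$ by $Y$ as a graph. Following the orthogonal trajectories of the foliation gives an embedding $F:[a,b]\times Y\to M$ which satisfies (i) and
\[ F^*\tilde g=e^{2t}(u^2dt^2+h_t). \]
Write the shape operator of $\Sigma_t$ as $L=e^{-t}(I+B)$, so that $\tr B=0$. By construction the following hold.
\begin{itemize}
\item The metric $u^2dt^2+h_t$ has uniformly bounded geometry to all orders, and all derivatives of $u$ and $B$ with respect to it are uniformly bounded.
\item $u-1$ and $B$ are small, and each $h_t$ is isometric to a metric covered by Lemma~\ref{loj}, with $h_0\in\mathcal Y_\theta$.
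\item $h_b$ is $C^1$-close to $h$.
\end{itemize}
Our aim is to prove
\begin{equation}\label{length}
\int_a^b\|\partial_th_t\|_{C^1(h_t)}\,dt\le C.
\end{equation}

Let $N=e^tu$, let $\nu$ be the unit normal, and let $R_\nu=\Rm(\cdot,\nu)\nu$. The induced metric on $\Sigma_t$ has derivative $2NL$. The Riccati and Gauss equations read
\[ \partial_tL=-\nabla^2N-N(L^2+R_\nu),\qquad\Ric_{\Sigma_t}=\Ric|_{\Sigma_t}-R_\nu+(\tr L)L-L^2. \]
In terms of $h_t$, $u$ and $B$ they give
\begin{align}
\partial_th_t&=2(u-1)h_t+2uB,\label{e1}\\
(\Delta+m)(u-1)&=-u|B|^2+O(e^t),\label{e2}\\
R_{h_t}&=m(m-1)-|B|^2+O(e^t),\label{e3}\\
E(h_t)&=mB+(1-u^{-1})I+u^{-1}(\partial_tB-B+\nabla^2u)+O(e^t).\label{e4}
\end{align}
Here we identify endomorphisms with bilinear forms by $h_t$, and $\partial_tB$ is the derivative of the endomorphism $B$. The terms $O(e^t)$ come from the ambient Ricci tensor. By (d) they are of this size in every $C^\ell$.

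Let $V_0$ be the common volume of the members of $\mathcal Y_\theta$. By \eqref{e1} and \eqref{e2},
\[ \frac{d}{dt}\Vol(h_t)=m\int_Y(u-1)=-\int_Yu|B|^2+O(e^t). \]
For a large constant $C_0$, the bounded function $q(t)=\Vol(h_t)-V_0-C_0e^t$ therefore satisfies
\[ -q'(t)\ge\tfrac12\int_Y|B|^2+e^t. \]
With $d_j$ as in Proposition~\ref{sum}, we obtain
\begin{equation}\label{dj}
e^j+\|B\|^2_{L^2([j-1,j+2]\times Y)}\le Cd_j.
\end{equation}

Take $\sigma$ from Lemma~\ref{loj}, and fix $\beta$ with $1/(2+\sigma)<\beta<1/2$. Since all derivatives of $B$ are bounded, interpolation and \eqref{dj} give
\[ \|B\|_{C^4([j,j+1]\times Y)}\le Cd_j^\beta. \]
The operator in \eqref{e2} is uniformly invertible, so $\|u-1\|_{C^3(h_t)}\le Cd_j^\beta$ for $t\in[j,j+1]$. By \eqref{e1} and \eqref{e4},
\begin{equation}\label{small}
\|\partial_th_t\|_{C^1(h_t)}+\|E(h_t)\|_{C^1(h_t)}\le Cd_j^\beta\quad\text{for }t\in[j,j+1].
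\end{equation}

Integrating \eqref{e3}, we find
\[ S(h_t)-2(m-1)V_0=2(m-1)q(t)-\int_Y|B|^2+O(e^t). \]
It matters here that $B$ enters only quadratically. Lemma~\ref{loj} and \eqref{small} now give
\[ |q(j)|\le C\bigl(d_j^{\beta(1+\sigma)}+d_j^{2\beta}+d_j\bigr)\le Cd_j^\gamma,\qquad\gamma=\beta(1+\sigma). \]
We have $\gamma<1$ and $\beta+\gamma>1$. Proposition~\ref{sum} yields $\sum_jd_j^\beta\le C$. Together with \eqref{small} this proves \eqref{length}, since the two remaining unit intervals contribute a bounded amount.

By \eqref{length}, all the $h_t$ are uniformly equivalent to $h_b$. The $t$-derivative of the Levi-Civita connection of $h_t$ is bounded by a multiple of $|\nabla\partial_th_t|$. So \eqref{length} also bounds $\nabla^{h_t}-\nabla^{h_b}$. As $\partial_th_t$ and $du$ are bounded, $u^2dt^2+h_t$ is $C$-comparable to $dt^2+h$. By (b) of Lemma~\ref{smoothing}, the same is true of $e^{-2t}F^*g$. This proves (ii), and Theorem~\ref{neck} follows.\qed

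\section{The Main Result}\label{result}
Let $\mathcal M(n,v,D;p,K)$ consist of the members of $\mathcal M(n,v,D)$ which satisfy \eqref{morrey}.

\begin{theorem}\label{main}
\textup{(A)} Let $n\ge4$ and $p>(n-1)/2$. For all $v,D,K>0$, the class $\mathcal M(n,v,D;p,K)$ contains finitely many diffeomorphism types.

\textup{(B)} Let $n\ge7$, $n\equiv3\pmod4$, and $1\le p<(n-1)/2$. For some $v,D,K>0$, the class $\mathcal M(n,v,D;p,K)$ contains infinitely many homotopy types.
\end{theorem}

Part (A) rests on two propositions.

\begin{proposition}\label{decomposition}
Suppose $\mathcal C$ has isolated singularities, and let $\eta$ be so small that Theorem~\ref{neck} applies to each of the finitely many densities $\theta<1$. Every sequence in $\mathcal C$ has a subsequence $M_i$, and a constant $N$, with the following property. There are at most $N$ $\eta$-necks $(x,a,b)$ in $M_i$, of densities less than $1$, such that the sets $A_x(a-2,b+2)$ are disjoint and
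\[ \int_{M_i\setminus\bigcup A_x(a,b)}\rho^{-n}\le N. \]
\end{proposition}

\begin{proposition}\label{finite}
If $\mathcal C\subset\mathcal M(n,v,D)$ has isolated singularities, it contains finitely many diffeomorphism types.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{decomposition}]
The singular set of any limit is closed and discrete. Indeed, if singular points $z_i$ converged to $z\ne z_i$, then by (F1) and (F3), rescaling by $d(z,z_i)^{-1}$ would give a tangent cone with a singular point other than the vertex.

By Lemma~\ref{loj} we may list the densities as $1=\theta_0>\theta_1>\dots>\theta_J$. We prove the following by induction on $k$.

\smallskip
$(*)_k$ \emph{Suppose $(M_i,r_i^{-2}g_i,y_i)\to(X,y)$. Suppose all points of $X$ at distance at most $R$ from $y$ have density at least $\theta_k$, and those at distance $R$ are regular. Then the assertion of the proposition holds with $M_i$ replaced by $B(y_i,Rr_i)$, and with all the sets $A_x(a-2,b+2)$ inside this ball.}
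\smallskip

The proposition is $(*)_J$ with $r_i=1$ and $R>D$.

On regions converging into a compact part of the regular set, $\rho\ge cr_i$ and the volume is at most $Cr_i^n$. Such regions contribute a bounded amount to the integral. This proves $(*)_0$. For $k\ge1$ it remains to treat arbitrarily small neighbourhoods of the finitely many singular points in $B(y,R)$.

Let $z$ be one of them. Choose $\delta\in(0,1)$ such that the closed $2\delta$-ball about $z$ lies in $B(y,R)$ and contains no other singular point. By induction we may assume that $z$ has density $\theta=\theta_k$. Fix $\theta'\in(\theta_k,\theta_{k-1})$ and points $z_i\to z$. Let $s_i>0$ be the largest number such that
\[ V(\cdot,s_i)\ge\theta'\quad\text{on }\overline B(z_i,\delta r_i), \]
and let $x_i$ be a point of this ball with $V(x_i,s_i)=\theta'$. Since $\theta<\theta'$, we have $s_i/r_i\to0$ by (F1). Also $x_i\to z$, because $V(\cdot,s_i)\to1$ near every regular point.

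Pass to a subsequence with $(M_i,s_i^{-2}g_i,x_i)\to(X',x')$. Every unit ball in $X'$ has volume ratio at least $\theta'$. So every point of $X'$ has density at least $\theta'$, and hence at least $\theta_{k-1}$.

Consider the asymptotic volume ratio of $X'$. It is at most $\theta'$ by the choice of $x_i$. It is at least $\theta$, because $V(x_i,R's_i)\ge V(x_i,\delta'r_i)$ for fixed $R'$, $\delta'$ and large $i$. It is the density of a limit cone by (F2), and so it equals $\theta$. By monotonicity of $V$, there are $R'$ and $\delta'<\delta/100$ such that, for large $i$,
\[ |V(x_i,r)-\theta|\le\eta\quad\text{for all }r\in[R's_i,\delta'r_i]. \]

Put $R''=R'/\eta$ and $\delta''=\eta\delta'$. Choose integers $a_i$, $b_i$ with
\[ R''\le e^{a_i}/s_i\le eR'',\qquad\delta''/e\le e^{b_i}/r_i\le\delta''. \]
Then $(x_i,a_i,b_i)$ is an $\eta$-neck of density $\theta$ for large $i$.

Let $R_0=e^{-3}R''$. By \eqref{rho}, the points of $X'$ at distance $R_0$ from $x'$ are regular. Hence $(*)_{k-1}$ applies to $B(x_i,R_0s_i)$, and this ball is disjoint from $A_{x_i}(a_i-2,b_i+2)$. By \eqref{rho} again, the region between the radii $R_0s_i$ and $e^{a_i}$ contributes a bounded amount. Finally, $B(z_i,\delta r_i)\setminus B(x_i,e^{b_i})$ converges into a compact part of the regular set of $X$. This proves $(*)_k$.
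\end{proof}

\begin{proof}[Proof of Proposition~\ref{finite}]
We use Cheeger's finiteness theorem~\cite{Cheeger70} in the following form; see~\cite[Chapter~11]{Petersen}. Say that a family of closed Riemannian $n$-manifolds is \emph{uniformly $C^1$} if every point is the centre of a chart, defined on a Euclidean ball of fixed radius, in which the metric is $C$-comparable to the Euclidean metric for a fixed $C$. Such a family contains finitely many diffeomorphism types if the diameters are bounded. For connected manifolds it suffices that the volumes be bounded above.

Suppose $M_i\in\mathcal C$ are pairwise non-diffeomorphic, and pass to the subsequence given by Proposition~\ref{decomposition}. Choose smooth functions $f_i$ with $\rho/2\le f_i\le2\rho$ and $|\nabla f_i|\le2$. The metrics $\hat g_i=f_i^{-2}g_i$ are uniformly $C^1$, since $\rho\le r_h$.

For each neck take $F$ and $(Y,h)$ from Theorem~\ref{neck}. By \eqref{rho} and (ii), $F^*\hat g_i$ is $C$-comparable to $dt^2+h$. By \eqref{rho}, (i) and Proposition~\ref{decomposition}, the complement of the sets $F([a+2,b-2]\times Y)$ has bounded $\hat g_i$-volume.

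We now shorten each neck. Choose a smooth function $w:[a,b]\to(0,1]$ which equals $1$ outside $[a+3,b-3]$ and has $\int_{a+3}^{b-3}w\le1$. Replace $F^*\hat g_i$ by $w^2dt^2+h$ on $[a+2,b-2]\times Y$, interpolating by fixed cut-off functions on the two adjacent unit intervals.

Where we interpolate, the new metric is $C$-comparable to $dt^2+h$. In the middle it is a Riemannian product of $(Y,h)$ with an interval of length between $2$ and $3$. Since $\mathcal Y$ is compact and there are at most $N$ necks, the new metrics on the $M_i$ are uniformly $C^1$ and have bounded volume. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}\,\textup{(A)}]
By H\"older's inequality we may assume $(n-1)/2<p<n/2$. We use the following theorem of Cheeger, Colding and Tian~\cite{CCT}; see also~\cite{Cheeger03}. Consider a noncollapsed limit of $n$-manifolds with a lower Ricci bound and a uniform bound on $\int|\Rm|^p$ over unit balls, where $1\le p\le n/2$. Then its singular set has Hausdorff dimension at most $n-2p$.

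Since \eqref{morrey} is scale-invariant, this applies to every limit cone of $\mathcal M(n,v,D;p,K)$. As $n-2p<1$, no such cone contains a line of singular points. So the class has isolated singularities, and Proposition~\ref{finite} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}\,\textup{(B)}]
Write $n=2l+1$, with $l\ge3$ odd. Let $X=T^*S^l$ carry Stenzel's Ricci-flat K\"ahler metric $g_0$ \cite{Stenzel}. It is asymptotic, with all derivatives, to a Ricci-flat cone metric $g_C$ at the rate $r^{-2l/(l-1)}$; see~\cite{CH}. The cross-section is the manifold $W$ of orthonormal pairs $(e,e')$ in $\mathbb R^{l+1}$. The circle acts isometrically on it by multiplying $e+ie'$ by $e^{is}$. Let $\xi_0$ be the corresponding Killing field of $g_C$.

Let $X_0\subset X$ be the disc bundle. For $j\ge1$ let
\[ M_j=(S^1\times X_0)\cup(D^2\times W), \]
glued by $(s,y)\mapsto(s,e^{ijs}y)$, where $s\in\mathbb R/2\pi\mathbb Z$.

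\emph{Step 1: topology.} As $l$ is odd, $W\to S^l$ has a section, and $W$ has the homology of $S^l\times S^{l-1}$. So $H_l(S^1\times W)$ is freely generated by the section and by $S^1\times S^{l-1}$. The map $S^1\times S^{l-1}\to S^l$, $(s,e')\mapsto\cos(js)\,e-\sin(js)\,e'$, has degree $\pm2j$, because $l-1$ is even. The two generators thus go to $(1,1)$ and $(0,\pm2j)$ in
\[ H_l(S^1\times X_0)\oplus H_l(D^2\times W)=\mathbb Z^2. \]
The map $H_{l-1}(S^1\times W)\to H_{l-1}(D^2\times W)$ is injective. The Mayer--Vietoris sequence gives $H_l(M_j)=\mathbb Z/2j$.

\emph{Step 2: linear equations on $X$.} In this step all decay estimates include the corresponding estimates for derivatives. Fix a small $\delta\in(0,1/2)$ with $g_0-g_C=O(r^{-2-\delta})$, avoiding the indicial roots of the operators below. We use the Fredholm theory of~\cite{LM}. A decaying tensor killed by the rough Laplacian $\Delta$ vanishes, by the maximum principle. Hence $\Delta$ can be inverted at decay rates between $2-2l$ and $0$.

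Cut off $\xi_0$ to a vector field on $X$, and correct it to a solution of $\Delta\xi=0$ with $\xi-\xi_0=O(r^{-1-\delta})$. The function $\dv\xi$ is harmonic and decays, so it vanishes. Therefore $\kappa=\mathcal L_\xi g_0$ is trace-free and divergence-free, and $\kappa=O(r^{-2-\delta})$. Solve
\[ \Delta\phi=-\tfrac14|\kappa|^2,\qquad\phi=O(r^{-\delta}), \]
and put $T=\nabla^2\phi+\frac12\mathcal L_\xi\kappa-\frac12\kappa\circ\kappa=O(r^{-2-\delta})$.

Differentiating $\tr\kappa=0$ and $\dv\kappa=0$ along the flow of $\xi$ gives
\[ \tr\mathcal L_\xi\kappa=|\kappa|^2,\qquad\dv\mathcal L_\xi\kappa=\dv(\kappa\circ\kappa)+\tfrac14d|\kappa|^2. \]
Hence $\dv T=\frac12d\tr T=-\frac18d|\kappa|^2$.

We claim that $\Delta_L\psi=2T$ has a solution $\psi=O(r^{-\delta})$, where $\Delta_L$ is the Lichnerowicz Laplacian. The cokernel consists of solutions of the homogeneous equation which are $O(r^{2-2l+\delta})$, and these lie in $L^2$. On a Calabi--Yau manifold such solutions correspond, through parallel bundle maps, to harmonic forms of types $(1,1)$, $(l-1,1)$ and $(1,l-1)$. On $X$ the space of $L^2$ harmonic forms is $H^2_c(X)$ in degree $2$, and the image of $H^l_c(X)\to H^l(X)$ in degree $l$; see~\cite{HHM}. The first vanishes because $l\ge3$, and the second because $S^l$ has Euler number $0$. This proves the claim.

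The $1$-form $\dv\psi-\frac12d\tr\psi$ is harmonic and decays, so it vanishes. Thus the linearization of $\Ric$ at $g_0$ sends $\psi$ to $T$.

\emph{Step 3: an almost Ricci-flat metric on $\mathbb R\times X$.} For small $\omega$ set
\[ G_\omega=(1+\omega^2\phi)^2dz^2+(g_0+\omega^2\psi)_{\alpha\beta}(dy^\alpha+\omega\xi^\alpha dz)(dy^\beta+\omega\xi^\beta dz). \]
After straightening by the flow of $\xi$, this has the form $N^2dz^2+g_z$. At $z=0$ we have $\dot g=\omega\kappa+O(\omega^3)$ and $\ddot g=\omega^2\mathcal L_\xi\kappa+O(\omega^4)$. Up to $O(\omega^3)$, the tangential, normal and mixed parts of $\Ric(G_\omega)$ are
\[ \omega^2\bigl(T-\nabla^2\phi-\tfrac12\mathcal L_\xi\kappa+\tfrac12\kappa\circ\kappa\bigr),\quad-\omega^2\bigl(\Delta\phi+\tfrac14|\kappa|^2\bigr),\quad\tfrac\omega2(\dv\kappa-d\tr\kappa). \]
All three vanish. The tensors $\kappa$, $\phi$, $\psi$ are bounded on $X$, together with their covariant derivatives and their Lie derivatives along $\xi$. So $|\Ric(G_\omega)|\le C\omega^3$ everywhere. The same formulas show that, for fixed $j$ and small $\omega$, we have $|\Rm(G_\omega)|\le C(1+r)^{-2}$ on $\{\omega r\le2j\}$, with $C$ independent of $j$.

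\emph{Step 4: the metric on $M_j$.} Fix $j$. For small $\varepsilon$ put $\omega=\varepsilon j$ and $s=\varepsilon z$. The metric $\varepsilon^2G_\omega$ descends to $S^1\times X$, and its Ricci curvature is at most $C\varepsilon j^3$ in norm.

On $\{1/2\le\varepsilon r\le2\}$ it converges smoothly, as $\varepsilon\to0$, to the pull-back of $ds^2+g_C$ under the gluing map. Fix a metric on $D^2\times W$, independent of $j$, which has this part of $ds^2+g_C$ as a collar. Join the two metrics by a cut-off function, and take $\varepsilon=\varepsilon_j$ sufficiently small. The resulting metrics on the $M_j$ have bounded Ricci curvature and diameter, and their volumes are bounded below.

On the inner part $|\Rm|\le C\varrho^{-2}$, where $\varrho=\varepsilon(1+r)$, and elsewhere the curvature is bounded. The function $s$ is uniformly Lipschitz. On each of its level sets, $\{\varrho\le\lambda\}$ has volume at most $C\lambda^{n-1}$. Hence
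\[ \Vol\bigl(B(x,R)\cap\{\varrho\le\lambda\}\bigr)\le CR\lambda^{n-1}\quad\text{for }\lambda\le R\le1. \]
Since $2p<n-1$, summing over dyadic $\lambda$ gives \eqref{morrey} with $K$ independent of $j$. One fixed rescaling of all the metrics achieves $|\Ric|\le n-1$.
\end{proof}

\begin{corollary}\label{einstein}
Each of the following classes contains finitely many diffeomorphism types.
\begin{itemize}
\item[(1)] The members of $\mathcal M(n,v,D)$, $n\ge4$, such that $\Vol\{|\Rm|>s\}\le Ks^{-n/2}$ for all $s>0$.
\item[(2)] Closed connected $5$-manifolds with $\Ric=4g$ and $\Vol\ge\lambda\Vol(S^5)$, for any fixed $\lambda>1/2$.
\item[(3)] Closed connected strictly nearly K\"ahler $6$-manifolds with $\Ric=5g$ and $\Vol\ge\lambda\Vol(S^6)$, for any fixed $\lambda>1/2$.
\end{itemize}
\end{corollary}
\begin{proof}
In case (1), integrating the distribution function gives \eqref{morrey} for every $p<n/2$, so Theorem~\ref{main} applies.

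In cases (2) and (3) the diameter is at most $\pi$, and every limit cone has density at least $\lambda$ by the Bishop--Gromov inequality. By Proposition~\ref{finite} it suffices to show that the class has isolated singularities.

If it does not, choose a limit cone $\mathbb R^k\times C(Y)\ne\mathbb R^n$ with $k\ge1$ maximal. Tangent cones at points outside $\mathbb R^k$ split off $\mathbb R^{k+1}$, and so are Euclidean. Hence $Y$ is a smooth Einstein manifold other than the unit sphere. Singular sets have codimension at least $4$ by~\cite{CN}, so $\dim Y\ge3$. If $\dim Y=3$, then $Y$ is a non-trivial quotient of $S^3$, and the density is at most $1/2$. This is impossible.

The only remaining case is $n=6$, $k=1$. On the manifolds in (3), $|\nabla J|$ is a universal constant. So the regular set of the limit cone carries a parallel orthogonal complex structure. Applying it to the direction of the line gives a non-zero parallel vector field $Z$ on the regular part of $C(Y)$. The function $\langle r\partial_r,Z\rangle$ is harmonic and homogeneous of degree $1$. Thus $\dim Y$ is an eigenvalue of $-\Delta$ on $Y$. By Obata's theorem $Y$ is the unit sphere, which is a contradiction.
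\end{proof}

\begin{remark}
The hypothesis \eqref{morrey} enters the proof of Theorem~\ref{main}\,(A) only to exclude lines of singular points. The manifolds in Theorem~\ref{main}\,(B) concentrate curvature along a circle, and all their topological variety lies in a thin tube about it. They have bounded Ricci curvature, but the construction does not make them Einstein. We do not know whether such a sequence can consist of closed Einstein manifolds.
\end{remark}

\end{document}
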